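\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cusp}{\mathrm{cusp}}
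\newcommand{\Sie}{\mathfrak{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The sixth moment of spinor $L$-functions for $\GSp(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the bound predicted by the Lindelöf hypothesis for the sixth moment of the spinor $L$-functions of generic Hecke--Maaß cusp forms of level one on $\GSp(4)$. The bound is uniform in the two spectral parameters and in a range of heights on the critical line, and it includes non-tempered forms. Six is the critical order for this family: the same bound for any higher moment would break convexity. The proof realises the cube of the $L$-function as a period of an Eisenstein series on $\GL(4)$, and rests on an $L^2$-estimate for the restriction of such series to $\GSp(4)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

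\section{Introduction}

\subsection{Moments in families}

The Lindelöf hypothesis is not known for any $L$-function, but it can sometimes be proved on average over a family. Progress is then measured by the order of the moment that one can control. There is a critical order, at which discarding all terms but one gives back the convexity bound. For Maaß forms on $\GL(2)$ with spectral parameter at most $T$ this order is four, and the bound $T^{2+\eps}$ for the fourth moment is a classical consequence of the spectral large sieve \cite{di}.

On $\GSp(4)$ there are about $T^6$ Hecke--Maaß cusp forms with spectral parameters of size $T$. Their spinor $L$-functions have conductor about $T^4$, so the critical order is six. The study of these moments was begun by Comtat, Lesesvre and Man \cite{clm}. From an effective Kuznetsov formula they deduced the bound $T^{35/4+\eps}$ for the \emph{second} moment, where the Lindelöf hypothesis predicts $T^{6+\eps}$. In this paper we prove the bound $T^{6+\eps}$ for the \emph{sixth} moment.

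\subsection{Main technical results}

The cube of a central value is a Dirichlet polynomial of length $T^6$, whereas the large sieve of \cite[Theorem 1.3]{clm} starts to lose at length $T^{13/12}$. We therefore avoid Dirichlet polynomials and Kloosterman sums altogether. Our tools are:
\begin{itemize}
\item an explicit formula for the period over $\GSp(4)$ of a cusp form against a minimal parabolic Eisenstein series on $\GL(4)$ (Proposition \ref{prop:period});
\item a lower bound for the spectral transform in that formula (Theorem \ref{thm:local});
\item an upper bound for the restriction of the Eisenstein series to $\GSp(4)$ (Theorem \ref{thm:restriction}).
\end{itemize}
Bessel's inequality then bounds the moment.

This scheme, including the average over small translates and the use of an open orbit to choose vectors, is due to Bernstein and Reznikov \cite{br}, who applied it to triple products on compact surfaces; see \cite{fs} for $\GL(n)$. The period belongs to the family of Rankin--Selberg integrals for odd orthogonal groups studied by Ginzburg \cite{gi} and Soudry \cite{so}, in the case $\SO(5)\subset\SO(6)$.

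\subsubsection{The spectral transform}
We evaluate the archimedean integral as three gamma quotients times an integral over an open orbit, in analogy with a formula for $\GL(n)$ in \cite{llss}. The larger spectral parameter makes the integrand oscillate in only four of the six directions of the flag manifold of $\GL(4)$. A bump function on a box of volume $T_1^{-2}T_2^{-4}$ therefore detects all forms with parameters bounded by $T_1\le T_2$.

\subsubsection{The restriction}
The main difficulty is in the cusps. A small neighbourhood of the space of symplectic lattices, inside the space of all lattices of rank four, overlaps itself about $\ell^{-2}$ times near a lattice with shortest vector of length $\ell$. An Eisenstein series does not decay enough to absorb this factor. We subtract certain constant terms which cusp forms on $\GSp(4)$ do not see, and expand the remainder in a Fourier series relative to the shortest vector. Every surviving term then gains at least $\ell^2$; for one of them this is because a symplectic lattice is isometric to its dual. Rankin--Selberg unfolding was used to control wave packets in the cusps of $\GL(n)$ by Nelson \cite[Theorem 4.1]{ne}, and our subtraction is a variant of the mixed truncation of \cite{jlr}.

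\subsection{Consequences}

Let $\varpi$ run over an orthogonal basis of generic Hecke--Maaß cusp forms for $\mathrm{Sp}(4,\Z)$, with spectral parameters ordered so that $|\mu_1(\varpi)|\le|\mu_2(\varpi)|$. Write $\mathcal F(T_1,T_2)$ for the set of those with $|\mu_1|\le T_1$ and $|\mu_2|\le T_2$.

\subsubsection{The sixth moment}

\begin{thm}[Sixth moment]\label{thm:main}
Let $1\le T_1\le T_2$, $t\in[-T_1,T_1]$ and $\eps>0$. Then
\[
\sum_{\varpi\in\mathcal F(T_1,T_2)}\big|L(\tfrac12+it,\varpi,\Spin)\big|^6\ll_\eps T_1^2T_2^{4+\eps}.
\]
\end{thm}

\begin{rk}
The spectral box has Plancherel measure $\asymp T_1^2T_2^4$, so this is the Lindelöf hypothesis on average. For $T_1=T_2=T$, a single term gives $L(\frac12,\varpi,\Spin)\ll T^{1+\eps}$, which is the convexity bound when both parameters have size $T$.
\end{rk}

\begin{rk}
For holomorphic Siegel forms of large weight, Blomer \cite{bl} evaluated the second moment of the spinor $L$-function, and Blomer and Das \cite{bd} a mixed moment with the standard $L$-function, both with the weights of Kitaoka's formula. Periods have been used to estimate moments in arbitrary rank by Nelson and Venkatesh \cite{nv} on compact quotients, and by Jana and Nunes \cite{jn} for $\GL(n)$ ordered by conductor. None of these results covers the present family. Theorem \ref{thm:main} is an upper bound only, and we do not treat the standard $L$-function.
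\end{rk}

\subsubsection{Lower moments and large values}

\begin{cor}\label{cor:main}
\textup{(A)} For $T_1$ sufficiently large, $T_2\ge3T_1$ and $0<k\le6$,
\[
\sum_{\substack{T_1\le|\mu_1(\varpi)|\le2T_1\\ T_2\le|\mu_2(\varpi)|\le2T_2}}\big|L(\tfrac12,\varpi,\Spin)\big|^k\ll_\eps T_1^2T_2^{4+\eps}.
\]
\textup{(B)} For $0\le\theta\le1$, the number of $\varpi\in\mathcal F(T,T)$ with $|L(\frac12,\varpi,\Spin)|\ge T^\theta$ is $O_\eps(T^{6(1-\theta)+\eps})$.
\end{cor}

For $k=2$, statement (A) removes the factor $T_1^2T_2^{3/4}+T_1^{-M}T_2$ from \cite[Theorem 1.4]{clm}.

\subsection{Structure of the paper}
Section \ref{sec:setting} fixes notation and collects the results that we quote. The period formula is proved in Section \ref{sec:period}. Sections \ref{sec:local} and \ref{sec:restriction} contain the local and the global estimate, and are independent of each other. Section \ref{sec:consequences} combines them.

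\section{Automorphic forms on $\GSp(4)$ and $\GL(4)$}\label{sec:setting}

\subsection{The groups}

Matrices act on row vectors, with standard basis $e_1,\dots,e_4$. Let $H=\mathrm{PGL}(4)$, and let $G\subset H$ be the projective similitude group of
\[
\omega(x,x')=x_1x_4'+x_2x_3'-x_3x_2'-x_4x_1'.
\]
Real points are represented by matrices of determinant $\pm1$. The sign of the similitude is a character $\chi$ of $G(\R)$. Put $K=\mathrm{PO}(4)$ and $K_G=K\cap G(\R)$.

Let $N$ be the upper triangular unipotent subgroup of $H$ and $U=N\cap G$. A diagonal element $a=\diag(a_1,\dots,a_4)$ has coordinates $y_i=a_i/a_{i+1}$. It lies in $G$ exactly when $y_1=y_3$, and in that case the modular characters of the two Borel subgroups are
\begin{equation}\label{eq:delta}
\delta_G(a)=|y_1|^4|y_2|^3,\qquad \delta_H(a)=|y_1|^6|y_2|^4.
\end{equation}
Let $V_j$ be the span of the last $j$ basis vectors, and $P\subset H$ the stabiliser of $V_1$. The Klingen parabolic subgroup of $G$ is $P_K=P\cap G$, and the Siegel parabolic subgroup $P_S$ is the stabiliser of $V_2$ in $G$.

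We write $[G]=G(\Q)\bs G(\A)$, and similarly for other groups. Unipotent quotients have volume one. All our functions on $G(\A)$ and $H(\A)$ are right invariant under the $\widehat\Z$-points, and we pass freely between adelic and real quotients. Let $\psi$ be the standard character of $\Q\bs\A$, and put $\psi(u)=\psi(u_{12}+u_{23})$ for $u\in U$.

\subsection{Cusp forms and spectral parameters}

For $\mu\in\C^2$ let $I_G(\mu)$ be the space of smooth functions on $G(\R)$ with
\[
f(uag)=|y_1|^{2+\mu_1+\mu_2}|y_2|^{3/2+\mu_2}f(g).
\]
With $w_0$ the long Weyl element, the Jacquet integral
\[
W_f(g)=\int_{U(\R)}f(w_0ug)\overline{\psi(u)}\,du
\]
converges absolutely for $0<\Re\mu_1<\Re\mu_2$. For fixed $f|_{K_G}$ it continues holomorphically to all $\mu$. It has moderate growth and decays rapidly as $|y_1|$ or $|y_2|$ tends to infinity, locally uniformly in $\mu$ \cite[Chapter 15]{wa}.

A generic Hecke--Maaß cusp form $\varpi$ generates an irreducible, globally generic cuspidal representation $\pi$ of $G(\A)$. It is unramified at all primes, and $\pi_\infty\simeq I_G(\mu)\otimes\chi^\eta$ with $\eta\in\{0,1\}$. The parameter $\mu$ is determined up to permutation and signs. The transfer to $\GL(4)$ \cite{as} and the bounds of \cite{bb} give $|\Re\mu_j|\le9/22$. There are $O(T^6)$ forms in $\mathcal F(T,T)$ \cite{do}.

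By unitarity $-\overline\mu$ is a Weyl conjugate of $\mu$. When $|\mu_2|>1$ we may and do assume that one of the following holds, with $0<\sigma\le9/22$ and $\tau\in\R$:
\begin{equation}\label{eq:types}
\text{(i)}\ \ \mu\in i\R^2,\qquad \text{(ii)}\ \ \mu=(-\sigma,i\tau),\qquad \text{(iii)}\ \ \mu=(\sigma+i\tau,-\sigma+i\tau).
\end{equation}
Let $\|\cdot\|_\mu$ be the invariant norm on $I_G(\mu)$ for which the vector $f^\circ$ equal to $1$ on $K_G$ has norm one. In case (i) it is the norm of $L^2(K_G)$. For $f\in I_G(\mu)$, let $\varphi_f\in\pi$ be the cusp form with Whittaker function $\chi^\eta W_f\prod_pW_p$, where $W_p$ is unramified and $W_p(1)=1$.

\subsection{$L$-functions}

If $x_1^{\pm1},x_2^{\pm1}$ are the Satake parameters at $p$, the Euler factor of $L(z,\varpi,\Spin)$ is $\prod_{i,\pm}(1-x_i^{\pm1}p^{-z})^{-1}$. The transfer of $\pi$ to $\GL(4)$ is cuspidal, or a sum of two cuspidal representations of $\GL(2)$ \cite{as}. Hence $L(z,\varpi,\Spin)$ is entire and satisfies the convexity bound. In particular it is bounded polynomially in $|z|+|\mu_2|$ in vertical strips.

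\begin{lem}\label{lem:norm}
If $|\mu_2|>1$, then $\|\varphi_f\|^2\ll_\eps|\mu_2|^\eps\|f\|_\mu^2$.
\end{lem}

\begin{proof}
By irreducibility it suffices to treat $f^\circ$, and this is \cite[Lemma 2.2]{clm}. Indeed, the formula of Chen and Ichino \cite[Theorem 1.1]{ci} reads
\[
\|\varphi_{f^\circ}\|^2\asymp L(1,\varpi,\Ad)\prod_{b\in\{2\mu_1,\,2\mu_2,\,\mu_2\pm\mu_1\}}\Big|\frac{\Gamma_\R(1-b)}{\Gamma_\R(1+b)}\Big|
\]
in our normalisation, where $\Gamma_\R(z)=\pi^{-z/2}\Gamma(z/2)$. By Stirling's formula the product is $\asymp1$ in each case of \eqref{eq:types}, and $L(1,\varpi,\Ad)\ll|\mu_2|^\eps$ by \cite{li}.
\end{proof}

\subsection{Eisenstein series on $\GL(4)$}

We parametrise the character $\prod_i|a_i|^{\nu_i}$, where $\sum_i\nu_i=0$, by
\[
s=(s_1,s_2,s_3)=(\nu_1+\nu_2,\ \nu_1+\nu_3,\ \nu_2+\nu_3).
\]
The six linear forms $\nu_i-\nu_j$ with $i<j$ are then the forms $s_i\pm s_j$ with $i<j$. We denote them by $\alpha(s)$.

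Let $I_H(s)$ be the normalised principal series of $H(\R)$, and $\mathcal X$ the real flag manifold of $H$. A function $v\in C^\infty(\mathcal X)$ gives a vector $v_s\in I_H(s)$ which equals $v$ on $K$. We extend it to $H(\A)$ by the spherical vectors at the primes, and let $E(g;v_s)$ be the associated Eisenstein series.

This series continues meromorphically, with moderate growth, and is holomorphic for $s\in i\R^3$. Its constant term along a parabolic subgroup is a sum, over Weyl elements $w$, of the Eisenstein series on the Levi subgroup attached to the vectors $M(w,s)v_s$. For $s\in i\R^3$ the global intertwining operators $M(w,s)$ preserve the norm $\|\cdot\|$ of $L^2(K)$. See \cite{mw}, and \cite{la} for smooth vectors.

\section{Explicit period formula}\label{sec:period}

Let $h\in H(\R)$ and $g\in G(\R)$ have rows $h_i$ and $g_i$. Define the vector $h^*$ by $\omega(h^*,x)=\det(x,h_2,h_3,h_4)$, and put
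\begin{gather*}
\Delta_0=\omega(h_3,h_4),\qquad \Delta_1=\det(h_3,h_4,g_3,g_4),\qquad \Delta_2=\det(h^*,h_4,g_3,g_4),\\
\Delta_3=\omega(h^*,g_4),\qquad \Delta_4=\omega(h_4,g_4).
\end{gather*}
Let $\mathcal X_G$ be the real flag manifold of $G$, and $\mathcal O\subset\mathcal X\times\mathcal X_G$ the set where no $\Delta_i$ vanishes. Set
\begin{equation}\label{eq:kernel}
\begin{gathered}
\mathcal K(h,g)=\prod_{i=0}^4|\Delta_i|^{1/2+z_i}\sgn(\Delta_i)^\eta,\\
(z_0,\dots,z_4)=(s_1-\mu_2,\ \mu_2-s_2,\ s_2-\mu_1,\ \mu_1-s_3,\ \mu_1+s_3).
\end{gathered}
\end{equation}
We show in Section \ref{subsec:arch} that $G(\R)$ acts simply transitively on $\mathcal O$, so that $\mathcal O$ inherits the Haar measure, and that $v_s(h)f(g)\mathcal K(h,g)$ is a function on $\mathcal O$. With $\Gamma_\eta(z)=\Gamma_\R(z+\eta)/\Gamma_\R(1-z+\eta)$, define
\begin{align*}
\gamma(s,\mu)&=\Gamma_\eta(\tfrac12+s_2-\mu_2)\,\Gamma_\eta(\tfrac12+s_3-\mu_1)\,\Gamma_\eta(\tfrac12+s_3-\mu_2),\\
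\mathcal Z(v_s,f)&=\gamma(s,\mu)\int_{\mathcal O}v_s\,f\,\mathcal K.
\end{align*}

\begin{prop}[Period formula]\label{prop:period}
Suppose that $\operatorname{supp}v\times\operatorname{supp}f\subset\mathcal O$. Then, as meromorphic functions of $s$,
\[
\int_{[G]}E(g;v_s)\varphi_f(g)\,dg=C_\eta\,\frac{\prod_{j=1}^3L(\frac12+s_j,\varpi,\Spin)}{\prod_\alpha\zeta(1+\alpha(s))}\,\mathcal Z(v_s,f),
\]
where $C_\eta\ne0$ depends only on $\eta$ and the measures.
\end{prop}

\subsection{Unfolding}

Take $\Re s$ deep in the positive chamber, with $\Re s_3$ large. Write $E(g;v_s)=\sum_{\gamma\in P(\Q)\bs H(\Q)}E^P(\gamma g)$, where $E^P$ is an Eisenstein series on the Levi subgroup $\GL(3)$ of $P$. Since $G(\Q)$ is transitive on lines, the period is the integral of $E^P\varphi_f$ over $P_K(\Q)\bs G(\A)$.

The centre $U_0$ of $U$ lies in the unipotent radical of $P$, so we may replace $\varphi_f$ by its average over $[U_0]$. We expand that average in $(u_{12},u_{13})$, and then in $u_{23}$. The two constant terms vanish by cuspidality along $P_K$ and $P_S$. What remains is the sum of the translates, by $U(\Q)\bs P_K(\Q)$, of the Whittaker function $W$ of $\varphi_f$.

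The quotient $U/U_0$ is the maximal unipotent subgroup of $\GL(3)$, and integrating over it produces the Whittaker function of $E^P$. The period therefore equals
\begin{equation}\label{eq:unfolded}
\int_{U(\A)\bs G(\A)}W(g)\int_{(U/U_0)(\A)}v_s(w_1ug)\psi(u)\,du\,dg,
\end{equation}
where $w_1$ has rows $e_3,e_2,e_1,e_4$. This is a product of local integrals.

\subsection{The arithmetic factor}

Let $p$ be a prime and $y_1=p^m$, $y_2=p^n$. Both Whittaker functions vanish unless $m,n\ge0$. Put $\lambda=(m+n,m)$. By the Casselman--Shalika formula \cite{cs}, $W_p=\delta_G^{1/2}\mathrm{sp}_\lambda(x_1,x_2)$, where $\mathrm{sp}_\lambda$ is the character of $\mathrm{Sp}(4,\C)$ of highest weight $\lambda$. The inner integral in \eqref{eq:unfolded} is $\delta_H^{1/2}\prod_{i<j}(1-p^{-1-s_i+s_j})$ times the Schur polynomial
\[
\mathrm s_{(2m+n,m+n,m)}(p^{-\nu_1},p^{-\nu_2},p^{-\nu_3})=\mathrm s_\lambda(p^{-s_1},p^{-s_2},p^{-s_3}).
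\]
By \eqref{eq:delta} we have $(\delta_H/\delta_G)^{1/2}=p^{-(2m+n)/2}$. The Euler factor in Proposition \ref{prop:period} now follows by putting $X_j=p^{-1/2-s_j}$ in Littlewood's identity
\[
\sum_{\lambda_1\ge\lambda_2\ge0}\mathrm{sp}_\lambda(x_1,x_2)\,\mathrm s_\lambda(X_1,X_2,X_3)=\frac{\prod_{j<k}(1-X_jX_k)}{\prod_{i,j}(1-x_iX_j)(1-x_i^{-1}X_j)}.
\]
To verify this identity, multiply by the two Weyl denominators. By the Cauchy--Binet formula the left side becomes a $3\times3$ determinant. One column consists of ones, and the other two have entries $(x_i-x_i^{-1})/(X_j+X_j^{-1}-x_i-x_i^{-1})$. Cauchy's determinant formula gives the right side.

\subsection{The spectral transform}\label{subsec:arch}

\subsubsection{The open orbit}
Consider a point of $\mathcal O$. Since $\Delta_0\ne0$, the plane $\langle h_3,h_4\rangle$ is non-degenerate, and $G(\R)$ moves the flag of $h$ to that of $w_1$. The stabiliser of this flag preserves the planes $\langle e_1,e_4\rangle$, $\langle e_2,e_3\rangle$ and the lines $\langle e_4\rangle$, $\langle e_2\rangle$. Since $\Delta_3\Delta_4\ne0$, it moves $\langle g_4\rangle$ to $\langle e_1+e_3\rangle$, and only the elements $\diag(b,1,b,1)$ remain. Since $\Delta_1\Delta_2\neq0$, the Lagrangian plane $\langle g_3,g_4\rangle$ is spanned by $e_1+e_3$ and $e_2+xe_3+e_4$ with $x\ne0$. Exactly one $b$ turns $x$ into $1$. So the action is simply transitive.

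The function $v_s(h)f(g)$ is homogeneous in $h_4$, $h_3\wedge h_4$, $h^*$, $g_4$ and $g_3\wedge g_4$, of respective degrees
\[
-1-s_2-s_3,\quad -1-s_1+s_2,\quad -1-s_2+s_3,\quad -1-2\mu_1,\quad -1-\mu_2+\mu_1.
\]
Each of these five vectors occurs in exactly two of the $\Delta_i$, and $\mathcal K$ has the opposite degrees. Thus $v_sf\mathcal K$ is a function on $\mathcal O$.

Right translation by $g'\in G(\R)$ multiplies $\Delta_0,\Delta_2,\Delta_4$ by $\chi(g')$ and fixes $\Delta_1,\Delta_3$. Hence, for $(h,g)$ above $\mathcal O$,
\begin{equation}\label{eq:orbit}
\int_{G(\R)}v_s(hg')f(gg')\chi(g')^\eta\,dg'=\mathcal K(h,g)^{-1}\int_{\mathcal O}v_sf\mathcal K.
\end{equation}

\subsubsection{The gamma factors}
For $\xi\in\R_+^2$, let $W_f^\xi$ be the Jacquet integral for the character $e(\xi_1u_{12}+\xi_2u_{23})$, where $e(x)=e^{2\pi ix}$. The archimedean factor of \eqref{eq:unfolded} is the value at $\xi=(1,1)$ of
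\[
Z(\xi)=\int_{U_0(\R)\bs G(\R)}v_s(w_1g)\,W_f^\xi(g)\,\chi(g)^\eta\,dg.
\]
We let $\mu$ vary, keeping $f|_{K_G}$ fixed, and first work in the convex domain
\begin{equation}\label{eq:domain}
0<\Re\mu_1<\Re\mu_2,\qquad \Re s_1>\Re s_2>\Re s_3>\Re\mu_2-\tfrac12.
\end{equation}
Here both Jacquet integrals converge absolutely. In Iwasawa coordinates, $Z(\xi)$ is majorised for every $B$ by a multiple of
\[
\int_{\R_+^2}\frac{y_1^{1+\Re(s_2+s_3-\mu_1-\mu_2)}\,y_2^{1/2+\Re(s_3-\mu_2)}}{(1+y_1)^B(1+y_2)^B}\frac{dy_1dy_2}{y_1y_2},
\]
locally uniformly in all parameters. So $Z(\xi)$ is continuous in $\xi$ and holomorphic in $(s,\mu)$.

Let $\rho\in C_c^\infty(\R_+^2)$, with Fourier transform $\widehat\rho$. Opening $W_f^\xi$ and using \eqref{eq:orbit} gives
\begin{equation}\label{eq:smooth}
\int\rho(\xi)Z(\xi)\,d\xi=\int_{(U/U_0)(\R)}\frac{\widehat\rho(u_{12},u_{23})}{\mathcal K(w_1,w_0u)}\,du\cdot\int_{\mathcal O}v_sf\mathcal K,
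\end{equation}
provided that the $u$-integral converges absolutely, since Tonelli's theorem then justifies the interchange. At $(w_1,w_0u)$ we have $h^*=\pm e_2$, and up to fixed signs
\[
(\Delta_0,\dots,\Delta_4)=(1,\ u_{12}u_{23}-u_{13},\ u_{23},\ u_{13},\ 1).
\]
The substitution $u_{12}=x_1+x_2$, $u_{13}=x_2x_3$, $u_{23}=x_3$ turns the $u$-integral into
\begin{equation}\label{eq:gauss}
\pm\int_{\R^3}\widehat\rho(x_1+x_2,x_3)\prod_{j=1}^3|x_j|^{\theta_j-1}\sgn(x_j)^\eta\,dx,
\end{equation}
where $\theta_1,\theta_2,\theta_3$ are the three arguments in the definition of $\gamma(s,\mu)$. They have positive real parts on \eqref{eq:domain}. So \eqref{eq:gauss} converges absolutely on the non-empty open subset where $\Re(\theta_1+\theta_2)<1$.

For $\rho_0\in C_c^\infty(\R_+)$ and $\Re\theta>0$, Tate's local functional equation reads
\[
\int_\R\widehat{\rho_0}(x)|x|^{\theta-1}\sgn(x)^\eta\,dx=(-i)^\eta\,\Gamma_\eta(\theta)\int_0^\infty\rho_0(\xi)\xi^{-\theta}\,d\xi.
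\]
Applying it three times shows that \eqref{eq:gauss} is a fixed root of unity times
\[
\gamma(s,\mu)\int\rho(\xi)\,\xi_1^{-\theta_1-\theta_2}\xi_2^{-\theta_3}\,d\xi.
\]
As $\rho$ is arbitrary, $Z(1,1)$ is that root of unity times $\mathcal Z(v_s,f)$.

This identity extends holomorphically to \eqref{eq:domain}. It then extends to any given ball of parameters $\mu$ once $\Re s_3$ is large, because the growth properties of $W_f$ make $Z(1,1)$ holomorphic there. Meromorphic continuation in $s$ completes the proof of Proposition \ref{prop:period}. \qed

\section{Properties of the spectral transform}\label{sec:local}

\subsection{Statement of the result}

For $r\in H(\R)$ we write $rv_s$ for the right translate of $v_s$. For $t\in\R$ we put $s^t=(it,it,it)$.

\begin{thm}[Test vectors]\label{thm:local}
There is a compact neighbourhood $\Omega$ of the identity in $H(\R)$ with the following property. For $1\le T_1\le T_2$ there is $v\in C^\infty(\mathcal X)$ with $\|v\|=1$ such that:
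\begin{enumerate}
\item[(A)] \textbf{Regularity.} For $s\in i\R^3$, and any fixed $X$ of degree at most $6$ in the enveloping algebra of $H$, we have $\|Xv_s\|\ll(T_2+|s|)^6$.
\item[(B)] \textbf{Lower bound.} Let $r\in\Omega$ and $|t|\le T_1$, and let $\mu$ satisfy \eqref{eq:types} with $|\mu_j|\le T_j$. There is $f\in I_G(\mu)$ with $\operatorname{supp}(rv_s)\times\operatorname{supp}f\subset\mathcal O$, such that
\[
\|f\|_\mu\ll1\qquad\text{and}\qquad|\mathcal Z(rv_{s^t},f)|\gg T_1^{-1}T_2^{-2}.
\]
\item[(C)] \textbf{Growth.} For this $f$, the function $\mathcal Z(rv_s,f)$ is holomorphic and $O((T_2+|s|)^2)$ in the tube $|\Re s_j|\le1/20$.
\end{enumerate}
\end{thm}

\subsection{Choice of the vectors}

Fix $(x_0,x_0')\in\mathcal O$, and connected compact neighbourhoods of $x_0$ and $x'_0$ whose product lies in $\mathcal O$. We represent their points smoothly by elements of $K$ and $K_G$. Then each $\Delta_i$ has constant sign and size $\asymp1$. Fix a non-zero smooth function $\beta\ge0$ supported in the neighbourhood of $x_0'$.

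Let $A(x)$ be the plane in the flag $x\in\mathcal X$. The map $x\mapsto A(x)$ is a fibration with base of dimension four and fibres of dimension two. Choose Riemannian distances $d$ on $\mathcal X$ and on the base. Let $b\ge0$ be smooth, supported in $[-1,1]$ and equal to $1$ near $0$. For a small absolute constant $\eps_0$, let $v$ be the positive multiple of norm one of
\[
b\big(T_1d(x,x_0)/\eps_0\big)\;b\big(T_2d(A(x),A(x_0))/\eps_0\big).
\]
The support of this product, and the set where it equals $1$, have volume $\asymp T_1^{-2}T_2^{-4}$. Hence
\begin{equation}\label{eq:mass}
\int_{\mathcal X}v\asymp T_1^{-1}T_2^{-2}.
\end{equation}
The derivatives of $v$ of order $j$ have norm $O(T_2^j)$. An element of the Lie algebra acts on $v_s|_K$ as a vector field plus a function of size $O(1+|s|)$. This gives (A).

For $\Omega$ and $\eps_0$ small, $rv_s$ is supported in the chosen neighbourhood of $x_0$, around the point $x_r=x_0r^{-1}$. With $\mathcal K$ taken at $s=s^t$, define $f$ on $K_G$ by
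\[
f(x')=\frac{\beta(x')}{\gamma(s^t,\mu)\,\mathcal K(x_r,x')}.
\]
Put $Y=1+|t-\Im\mu_1|$, and $\sigma=0$ in case (i). Stirling's formula gives $|\Gamma_\eta(\frac12+z)|\asymp(1+|z|)^{\Re z}$ for $|\Re z|\le9/22+1/20$. In all three cases of \eqref{eq:types} we obtain
\begin{equation}\label{eq:gamma}
|\gamma(s^t,\mu)|\asymp Y^\sigma.
\end{equation}
In particular $f\ll1$ on $K_G$. Since $9/22+1/20<1/2$, the function $\gamma(s,\mu)$ has no pole in the tube, and (C) follows.

\subsection{The lower bound}

On $K$ we have $rv_{s^t}(x)=v(xr)e^{\phi(x)}$, where $\phi$ has bounded real part and gradient $O(1+|t|)$. By \eqref{eq:kernel}, the parameter $\mu_2$ enters $\mathcal K$ only through $|\Delta_1/\Delta_0|^{\mu_2}$, which depends on $x$ only through $A(x)$. All remaining exponents are $O(T_1)$.

On the support of $rv_s$ we have $d(x,x_r)\ll\eps_0/T_1$ and $d(A(x),A(x_r))\ll\eps_0/T_2$. Therefore
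\[
e^{\phi(x)-\phi(x_r)}\,\frac{\mathcal K(x,x')}{\mathcal K(x_r,x')}=1+O(\eps_0),
\]
with an absolute implied constant. We fix $\eps_0$ so that the real part is at least $1/2$. The measure on $\mathcal O$ has a smooth positive density, so \eqref{eq:mass} gives $|\mathcal Z(rv_{s^t},f)|\gg T_1^{-1}T_2^{-2}$. In case (i), the bound $f\ll1$ also gives $\|f\|_\mu\ll1$.

\subsection{Non-tempered parameters}

In cases (ii) and (iii) a simple reflection takes $\mu$ to $-\overline\mu$. Its coroot takes the value $-2\sigma$ on $\mu$; this value is $2\mu_1$ in case (ii) and $\mu_2-\mu_1$ in case (iii). The invariant norm is given by the corresponding normalised intertwining operator, which comes from $\mathrm{SL}(2,\R)$. Let $f=\sum_mf_m$ be the decomposition into weights $2m$ under left translation by the circle group of this $\mathrm{SL}(2,\R)$. The classical formula for the complementary series gives
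\begin{equation}\label{eq:compl}
\|f\|_\mu^2=\sum_{m\in\Z}\ \prod_{j=1}^{|m|}\frac{2j-1+2\sigma}{2j-1-2\sigma}\ \|f_m\|_{L^2}^2\ll\sum_{m\in\Z}(1+|m|)^{2\sigma}\|f_m\|_{L^2}^2.
\end{equation}

In case (ii) the circle fixes $g_3\wedge g_4$. Only $\Delta_3$ and $\Delta_4$ vary along it, and $z_3,z_4\ll1+|t|=Y$. In case (iii) it fixes $g_4$. Only $\Delta_1$ and $\Delta_2$ vary, and $z_1,z_2\ll1+|t-\tau|=Y$. By \eqref{eq:gamma}, in both cases $f\ll Y^{-\sigma}$, and its derivative along the circle is $O(Y^{1-\sigma})$. Hölder's inequality bounds \eqref{eq:compl} by a multiple of
\[
(Y^{-2\sigma})^{1-\sigma}(Y^{2-2\sigma})^{\sigma}=1.
\]
This proves (B), and with it Theorem \ref{thm:local}. \qed

\section{Properties of the restriction}\label{sec:restriction}

\subsection{Statement of the result}

For a function $\Psi$ of moderate growth on $[G]$, let $\|\Psi\|_\cusp$ be the supremum of $|\int_{[G]}\Psi\varphi|$ over smooth cusp forms $\varphi$ of norm one.

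Let $T\ge2$, and let $\Sigma\subset i\R^3$ be a cube of side $2\Lambda\ge1$ on which $|s|\le T$. Let $q$ be measurable on $\Sigma$ with $|q|\le1$. Suppose that $\|v\|=1$, and that $\|Xv_s\|\ll T^6$ for $s\in\Sigma$ and each fixed $X$ of degree at most $6$. We consider the wave packet
\[
\Phi(g)=\int_\Sigma q(s)E(g;v_s)\,ds,
\]
where $ds$ is Lebesgue measure.

\begin{thm}[Restriction]\label{thm:restriction}
For every compact set $\Omega\subset H(\R)$ and every $\eps>0$,
\[
\int_\Omega\|\Phi(\,\cdot\,r)\|_\cusp^2\,dr\ll_{\Omega,\eps}\Lambda^6T^\eps.
\]
\end{thm}

The proof uses five partial Whittaker coefficients, indexed by subsets $I\subset\{1,2,3\}$. Each comes with a weight $D_I$, given in terms of the absolute values of the Iwasawa coordinates:
\[
\begin{array}{c|ccccc}
I&\varnothing&\{2\}&\{3\}&\{2,3\}&\{1,2,3\}\\\hline
D_I&1&|y_2|&|y_3|&|y_2y_3^2|&|y_1y_2^2y_3^3|
\end{array}
\]
For $I\ne\{3\}$ let $N_I=N$, and let $L_I$ be the torus defined by $y_i=1$ for $i\in I$. For $I=\{3\}$ let $N_I=\{n\in N:n_{12}=0\}$, and let $L_I$ be the upper left $\GL(2)$. Put
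\[
\Phi_I(g)=\int_{[N_I]}\Phi(ng)\,\overline\psi\Big(\sum_{i\in I}n_{i,i+1}\Big)dn.
\]

\begin{lem}\label{lem:whittaker}
For each of these $I$, and $0<\eps<1$,
\[
\mathcal J_I:=\int_{L_I(\Q)N_I(\A)\bs H(\A)}|\Phi_I(g)|^2D_I(g)^{1+\eps}\,dg\ll_\eps\Lambda^6T^{7\eps}.
\]
\end{lem}

The lemma is proved in Section \ref{subsec:lemma}. We first show that the integral in Theorem \ref{thm:restriction} is bounded by such quantities.

\subsection{Lattices close to a symplectic lattice}

For a subspace $A\subset\Q^4$ of dimension $j$ with Plücker vector $p_A$, and $g\in H(\A)$, put $|A|_g=\|p_Ag\|\,|\det g|^{-j/4}$, with adelic norms. For real $g$ this is the covolume of $(A\cap\Z^4)g$. We have $|A|_{\gamma g}=|A\gamma|_g$ for $\gamma\in H(\Q)$, and
\begin{equation}\label{eq:weights}
D_{\{3\}}=\frac{|V_2|}{|V_1|^2},\qquad D_{\{2,3\}}=\frac{|V_3|}{|V_1|^3},\qquad D_{\{1,2,3\}}=\frac1{|V_1|^4}.
\end{equation}

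Let $\Sie_G$ be the Siegel set of all $uak\in G(\R)$ with $u$ in a bounded fundamental domain for $U(\Z)$ and $y_1,y_2\ge1/2$. For a sufficiently small constant $c>0$, depending on $\Omega$, the set $\Sie_G\Omega$ is contained in
\[
\Sie=\{nak:\ n\in N(\R),\ k\in K,\ y_1,y_2,y_3\ge c,\ c\le y_1/y_3\le1/c\}.
\]
Let $\Sie_0$ be the part of $\Sie$ where $y_1\le1/c$. On $\Sie$ we have
\begin{equation}\label{eq:selfdual}
a_1a_4\asymp a_2a_3\asymp1,\qquad |V_1|^{-2}=a_4^{-2}\asymp y_1^2y_2.
\end{equation}

\begin{lem}\label{lem:lattice}
There is $\kappa>0$ such that the following hold for $g\in\Sie$.
\begin{enumerate}
\item[(a)] We have $|V_1|_g\le1/\kappa$, and $|A|_g\ge\kappa|V_1|_g$ whenever $\dim A=3$.
\item[(b)] If $\dim A=2$ and $|A|_g<\kappa$, then $V_1\subset A\subset V_3$. In particular $A$ is Lagrangian. If moreover $g\in\Sie_0$, then $A=V_2$.
\end{enumerate}
\end{lem}

\begin{proof}
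The assertions are invariant under $N(\Z)$, so we may take $n$ bounded. Then $a^{-1}na$ is bounded, and $|A|_g\asymp\|p_Aa\|$ with $p_A$ primitive and integral. In dimension three this is $\gg a_2a_3a_4\asymp a_4$. Together with \eqref{eq:selfdual} this proves (a).

For a plane, the coordinate $p_{ij}$ is multiplied by $a_ia_j$. By \eqref{eq:selfdual} this factor is $\gg1$ unless $ij$ is $24$ or $34$. On $\Sie_0$ we also have $a_2a_4\gg1$. This proves (b).
\end{proof}

\begin{lem}\label{lem:thicken}
For any measurable $\Psi\ge0$ on $N(\Z)\bs\Sie$,
\[
\int_\Omega\int_{\Sie_G}\Psi(gr)\,dg\,dr\ll\int_{N(\Z)\bs\Sie}\Psi(h)\,|V_1|_h^{-2}\,dh.
\]
\end{lem}

\begin{proof}
Write $g=uak$ and $kr=n'a'k'$, with $n'$ and $a'$ in compact sets. Then $gr=n\,aa'k'$, where $n=uan'a^{-1}$ lies in a box $|n_{ij}|\ll a_i/a_j$. This box meets each coset of $N(\Z)$ in $O(\delta_H(a))$ points, while $dn'=\delta_H(a)^{-1}dn$. So the integral over $n'$ is at most a constant times the average over $N(\Z)\bs N(\R)$.

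The measure on $G$ contains the factor $\delta_G^{-1}$, and that on $H$ the factor $\delta_H^{-1}$. Their ratio is $y_1^2y_2\asymp|V_1|^{-2}$, by \eqref{eq:delta} and \eqref{eq:selfdual}.
\end{proof}

\subsection{Removing constant terms}

Let $C_A$ denote the constant term along the stabiliser in $H$ of a subspace $A$, and $C_j=C_{V_j}$. Define the $H(\Q)$-invariant function
\[
\Phi'(g)=\Phi(g)-\sum_{\dim A=2,\ |A|_g<\kappa}C_A\Phi(g).
\]
It has moderate growth. Fix $r\in\Omega$ and a cusp form $\varphi$ on $G$. By Lemma \ref{lem:lattice}(b), only Lagrangian planes occur at the points $gr$ with $g\in G(\A)$. These planes form one orbit under $G(\Q)$, so
\[
\int_{[G]}(\Phi-\Phi')(gr)\varphi(g)\,dg=\int_{P_S(\Q)\bs G(\A)}\one_{|V_2|_{gr}<\kappa}\,C_2\Phi(gr)\,\varphi(g)\,dg.
\]
This vanishes by cuspidality.

Next let $\mathcal D$ be the set of $g\in G(\R)$ such that $|A|_g>2|V_1|_g^2$ for every plane $V_1\subset A\subset V_3$. It is left invariant under $P_K(\Z)$ and under the real unipotent radical of $P_K$.

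For $g\in\mathcal D$ the lattice in $V_3/V_1$ has covolume one and minimum greater than $2|V_1|_g$. Hence $|V_1|_g<1$. A lattice vector outside $V_3$ pairs with $e_4$ to a non-zero integer, so it has length at least $|V_1|_g^{-1}$. Thus $\pm e_4g$ are the only shortest vectors of $\Z^4g$, and $P_K(\Z)\bs\mathcal D$ embeds in $G(\Z)\bs G(\R)$. By cuspidality along $P_K$, we may subtract $C_1C_3\Phi'(gr)$ on this subset without changing the integral against $\varphi$.

Reduction theory for $\GL(2)$ gives $\mathcal D\subset P_K(\Z)\Sie_G$. Moreover $y_1$ is bounded on $\Sie_G\setminus\mathcal D$, so $(\Sie_G\setminus\mathcal D)\Omega\subset\Sie_0$ provided that $c$ was chosen small enough. The Cauchy--Schwarz inequality and Lemma \ref{lem:thicken} now give
\begin{equation}\label{eq:split}
\int_\Omega\|\Phi(\,\cdot\,r)\|_\cusp^2\,dr\ll\int_{N(\Z)\bs\Sie}\frac{|(1-C_1C_3)\Phi'|^2}{|V_1|^2}+\int_{N(\Z)\bs\Sie_0}\frac{|C_1C_3\Phi'|^2}{|V_1|^2}.
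\end{equation}

\subsection{Expansion at the shortest vector}

\subsubsection{The second integral}
On $\Sie_0$, Lemma \ref{lem:lattice}(b) gives
\[
C_1C_3\Phi'=C_1C_3(1-C_2)\Phi+\one_{|V_2|\ge\kappa}\,\Phi_\varnothing.
\]
Here $|V_1|^{-2}\asymp y_2\gg1$, and $y_2$ is bounded when $|V_2|\ge\kappa$. So the second summand contributes $O(\mathcal J_\varnothing)$. The first summand is a Fourier series in $n_{23}$, whose terms are the translates of $\Phi_{\{2\}}$ by the rational diagonal matrices modulo $L_{\{2\}}(\Q)$. By Parseval's identity it contributes $O(\mathcal J_{\{2\}})$.

\subsubsection{The first integral}
The operators $C_1$ and $C_3$ are commuting orthogonal projections for the measure $|V_1|^{-2}dh$ on $N(\Z)\bs\Sie$. Since $1-C_1C_3=(1-C_1)+C_1(1-C_3)$, it suffices to treat $(1-C_1)\Phi'$ and $(1-C_3)\Phi'$.

The involution of $H$ given by the inverse of the adjoint for $\omega$ preserves $\Sie$ and interchanges $C_1$ with $C_3$. It commutes with the passage from $\Phi$ to $\Phi'$, and changes $|V_1|$ by a bounded factor on $\Sie$. It takes $\Phi$ to a wave packet satisfying the same hypotheses, with $s_3$ replaced by $-s_3$. So it suffices to treat $(1-C_1)\Phi'$.

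Let $R_j\subset H(\Q)$ consist of the matrices whose last $j$ rows are those of an upper triangular unipotent matrix. Thus $R_1=P(\Q)$, and $R_2,R_3,R_4$ are the groups $L_I(\Q)N_I(\Q)$ for $I=\{3\},\{2,3\},\{1,2,3\}$. Let $\Phi^{(2)}$ be the coefficient of $\Phi$ for the character $\psi(n_{34})$ of the unipotent radical of $P$. Let $\Phi^{(3)}$ be its coefficient for the character $\psi(n_{23}+n_{34})$ of $N_{\{3\}}$. Expanding along the fourth, third and second columns gives the absolutely convergent series
\begin{align}
\Phi(g)&=C_1\Phi(g)+\sum_{\gamma\in R_2\bs R_1}\Phi^{(2)}(\gamma g),\label{eq:f1}\\
\Phi^{(2)}(g)&=\Phi_{\{3\}}(g)+\sum_{\gamma\in R_3\bs R_2}\Phi^{(3)}(\gamma g),\label{eq:f2}\\
\Phi^{(3)}(g)&=\Phi_{\{2,3\}}(g)+\sum_{\gamma\in R_4\bs R_3}\Phi_{\{1,2,3\}}(\gamma g).\label{eq:f3}
\end{align}
For a plane $A\supset V_1$, the function $(1-C_1)C_A\Phi(g)$ is the sum of $\Phi_{\{3\}}(\gamma g)$ over those $\gamma\in R_2\bs R_1$ with $V_2\gamma=A$. On $\Sie$, every plane in the definition of $\Phi'$ contains $V_1$. Therefore \eqref{eq:f1}, \eqref{eq:f2} and Lemma \ref{lem:lattice} give, for $g\in\Sie$,
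\begin{equation}\label{eq:key}
(1-C_1)\Phi'(g)=\sum_{\gamma\in R_2\bs R_1}\Psi(\gamma g),
\end{equation}
where $\Psi$ is defined on all of $H(\A)$ by
\[
\Psi(g)=\one_{|V_1|_g\le1/\kappa}\Big(\one_{|V_2|_g\ge\kappa}\,\Phi_{\{3\}}(g)+\sum_{\gamma\in R_3\bs R_2}\big(\one_{|V_3|\ge\kappa|V_1|}\,\Phi^{(3)}\big)(\gamma g)\Big).
\]
The condition on $V_2$ comes from the subtraction. The other two hold automatically at the points in \eqref{eq:key}, by Lemma \ref{lem:lattice}(a).

The map $N(\Z)\bs\Sie\to P(\Z)\bs H(\R)$ has fibres of bounded size, by the Siegel property. Parseval's identity in \eqref{eq:key} thus yields
\[
\int_{N(\Z)\bs\Sie}\frac{|(1-C_1)\Phi'|^2}{|V_1|^2}\ll\int_{R_2\bs H(\A)}\frac{|\Psi|^2}{|V_1|^2}.
\]
The three indicator functions are left invariant under $N(\A)$. So we may apply Parseval's identity again, to the sum in $\Psi$ and then to \eqref{eq:f3}. We are left with the integrals of $|\Phi_I|^2|V_1|^{-2}$ over $L_I(\Q)N_I(\A)\bs H(\A)$, for $I=\{3\},\{2,3\},\{1,2,3\}$. All three are restricted to $|V_1|\le1/\kappa$. The first is also restricted to $|V_2|\ge\kappa$, and the second to $|V_3|\ge\kappa|V_1|$. By \eqref{eq:weights}, in each case
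\[
1\ll|V_1|^{-2}\ll D_I\ll D_I^{1+\eps}.
\]
So these integrals are $O(\mathcal J_I)$. Theorem \ref{thm:restriction} now follows from \eqref{eq:split} and Lemma \ref{lem:whittaker}. \qed

\subsection{Proof of Lemma \ref{lem:whittaker}}\label{subsec:lemma}

Let $W_I(g;v')$ be the adelic Jacquet integral of a vector $v'$ over the block $\GL(|I|+1)$ with simple roots $I$, so that $W_\varnothing(g;v')=v'(g)$. By the constant term formula, $\Phi_I$ is a sum over at most $24$ Weyl elements $w$ of the integrals
\[
\int_\Sigma q(s)\,W_I(g;M(w,s)v_s)\,ds.
\]
When $I=\{3\}$, the function $W_I$ must be replaced here by the Eisenstein series on $L_I=\GL(2)$ that it induces.

Write $g=nlyk$, with $n\in N_I(\A)$, $l\in L_I(\A)$, and $y$ diagonal with $y_i=1$ for $i\notin I$. The unitary character of the diagonal torus of $L_I$ by which $W_I$ transforms accounts for $3-|I|$ linear coordinates of $s$. We use the Cauchy--Schwarz inequality in the other $|I|$ coordinates, and then Plancherel's theorem on $[L_I]$. For $\GL(2)$ this is the inequality $\|\int E(v'_s)\,ds\|^2\ll\int\|v'_s\|^2ds$ for the continuous spectrum. We obtain
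\begin{equation}\label{eq:planch}
\mathcal J_I\ll\Lambda^6\sup_{w,\,s\in\Sigma}\ \int_{(\A^\times)^I}\int_K|W_I(yk;v')|^2\,\frac{D_I(y)^{1+\eps}}{\delta_H(y)}\,dk\,d^\times y,\qquad v'=M(w,s)v_s.
\end{equation}
The vector $v'$ is spherical at all primes, and we absorb its scalar factor into the archimedean component. By unitarity, $\|v'\|=1$ and $\|Xv'\|\ll T^6$ for $X$ of degree at most $6$. The integral in \eqref{eq:planch} factorises.

By the Casselman--Shalika formula, its finite part is a product of at most six factors $|\zeta(1+\alpha(s))|^{-2}$ and of a series majorised by
\[
\sum_{m\in\Z_{\ge1}^I}|\lambda(m)|^2\prod_{i\in I}m_i^{-1-\eps}.
\]
Here $\lambda(m)$ is a product of Schur polynomials at points of modulus one, so it is bounded by a power of the divisor function. The series is therefore $O_\eps(1)$. Since $1/\zeta(1+i\tau)\ll\log(2+|\tau|)$, the finite part is $O_\eps(T^\eps)$.

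Let $J(x;v')$ be the archimedean part, with the exponent $1+\eps$ replaced by $x$. For $x=1$ the integral over $y$ and over the maximal compact subgroup of the block is the Rankin--Selberg norm on the Whittaker model of $\GL(|I|+1,\R)$. This norm is invariant, so it is proportional to the norm of the irreducible unitary principal series. The constant can be computed on the spherical vector. By Stade's formula \cite{st}, the completed spherical Whittaker function with parameters $\nu'_i\in i\R$ has square norm $\prod_{i<j}|\Gamma_\R(1+\nu'_i-\nu'_j)|^2$, up to an absolute constant. This product is also the square modulus of the factor which completes the Jacquet integral. Hence
\[
J(1;v')=c_I\|v'\|^2
\]
for all smooth $v'$, with $c_I$ independent of $s$.

For $i\in I$, let $X_i$ be the simple root vector. Then $W_I(yk;\Ad(k^{-1})X_iv')=2\pi iy_iW_I(yk;v')$. Since $D_I$ is the absolute value of a monomial of degree at most $6$ in these $y_i$, we get $J(3;v')\ll\sum_XJ(1;Xv')\ll T^{12}$, where $X$ runs over a basis in degree at most $6$. By Hölder's inequality,
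\[
J(1+\eps;v')\le J(1;v')^{1-\eps/2}J(3;v')^{\eps/2}\ll T^{6\eps}.
\]
Inserting the two bounds in \eqref{eq:planch} proves the lemma. \qed

\section{Consequences}\label{sec:consequences}

\subsection{The sixth moment}

We prove Theorem \ref{thm:main}. There are finitely many forms with $|\mu_2|\le1$. By convexity they contribute $O(T_1^{6+\eps})$, which is admissible. From now on we omit them.

Take $\Omega$ and $v$ from Theorem \ref{thm:local}. Put $\Lambda=B\log(2T_2)$, with $B$ a large absolute constant. On the cube of points $s=s^t+i\xi$ with $\xi\in[-\Lambda,\Lambda]^3$, define
\[
q(s)=e^{-\xi\cdot\xi}\,k(\xi)\prod_\alpha\big(1-e^{-3\Lambda\alpha(s)}\big)\zeta(1+\alpha(s)),\qquad k(\xi)=\prod_{j=1}^3\frac{\sin\Lambda\xi_j}{\pi\xi_j}.
\]
Since $\zeta(1+i\tau)\ll|\tau|^{-1}+\log(2+|\tau|)$, we have $q\ll\Lambda^9$. Let $\Phi$ be the corresponding wave packet. It does not depend on $\varpi$. Theorem \ref{thm:local}(A) and Theorem \ref{thm:restriction} give
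\begin{equation}\label{eq:global}
\int_\Omega\|\Phi(\,\cdot\,r)\|_\cusp^2\,dr\ll T_2^\eps.
\end{equation}

Fix $r\in\Omega$. For $\varpi\in\mathcal F(T_1,T_2)$, take $f$ from Theorem \ref{thm:local}(B), and put
\[
F(s)=\mathcal Z(rv_s,f)\prod_{j=1}^3L(\tfrac12+s_j,\varpi,\Spin),\qquad \Theta(\xi)=e^{-\xi\cdot\xi}F(s^t+i\xi).
\]
For each $s$ we apply Proposition \ref{prop:period} to the vector $rv_s$. The zeta factors cancel, and
\begin{equation}\label{eq:packet}
\int_{[G]}\Phi(gr)\varphi_f(g)\,dg=C_\eta\int_{[-\Lambda,\Lambda]^3}\Theta(\xi)\,k(\xi)\prod_\alpha\big(1-e^{-3\Lambda\alpha(s^t+i\xi)}\big)\,d\xi.
\end{equation}

By Theorem \ref{thm:local}(C) and convexity, $\Theta$ is holomorphic for $|\Im\xi_j|\le1/20$, where it is $O(T_2^{B_0}e^{-|\xi|^2/2})$ for an absolute constant $B_0$. We may therefore extend the integral to $\R^3$, with an error $O(T_2^{-10})$. Shifting contours also gives
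\[
\widetilde\Theta(x):=\frac1{(2\pi)^3}\int_{\R^3}\Theta(\xi)e^{-ix\cdot\xi}\,d\xi\ll T_2^{B_0}e^{-|x|/20}.
\]
Now expand the product over $\alpha$ in \eqref{eq:packet}. Each term is a constant of modulus one times $e^{-3i\Lambda m\cdot\xi}$ with $m\in\Z^3$, and
\[
\int_{\R^3}\Theta(\xi)k(\xi)e^{-3i\Lambda m\cdot\xi}\,d\xi=\int_{3\Lambda m+[-\Lambda,\Lambda]^3}\widetilde\Theta(x)\,dx.
\]
A non-empty sum of positive roots is non-zero, so $m=0$ only for the term $1$. For $B$ large, that term gives $\Theta(0)+O(T_2^{-10})$ by Fourier inversion, and all others are $O(T_2^{-10})$. Hence \eqref{eq:packet} equals $C_\eta F(s^t)+O(T_2^{-10})$.

By Theorem \ref{thm:local}(B) and Lemma \ref{lem:norm} we have $\|\varphi_f\|^2\ll T_2^\eps$, and we conclude that
\[
\frac{|L(\frac12+it,\varpi,\Spin)|^6}{T_1^2T_2^4}\ll|F(s^t)|^2\ll\frac{T_2^\eps}{\|\varphi_f\|^2}\Big|\int_{[G]}\Phi(gr)\varphi_f(g)\,dg\Big|^2+T_2^{-20}.
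\]
The forms $\varphi_f$ attached to distinct $\varpi$ are orthogonal, and there are $O(T_2^6)$ of them. By Bessel's inequality,
\[
\sum_{\varpi}\big|L(\tfrac12+it,\varpi,\Spin)\big|^6\ll T_1^2T_2^{4+\eps}\,\|\Phi(\,\cdot\,r)\|_\cusp^2+1
\]
for every $r\in\Omega$. Integrating over $\Omega$ and using \eqref{eq:global} proves Theorem \ref{thm:main}. \qed

\subsection{Lower moments and large values}

The sum in Corollary \ref{cor:main}(A) has $O(T_1^2T_2^{4+\eps})$ terms, by the weighted Weyl law \cite[Theorem 1.1]{clm} and the bound for the weights in \cite[Lemma 2.2]{clm}. Statement (A) follows from Theorem \ref{thm:main} and Hölder's inequality. For (B), each form in question contributes at least $T^{6\theta}$ to a sum which is $O(T^{6+\eps})$. \qed

\end{document}
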